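# Willmore immersions in every conformal class, and minimal surfaces with planar ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every immersion of a closed surface in ℝ³ is regularly homotopic to a Willmore immersion inducing any prescribed conformal structure. Our Willmore surfaces are inversions of complete minimal surfaces with embedded planar ends. On a Riemann surface of genus g ≥ 1, every number n ≥ 26g+6 of ends occurs, and linear growth in g is necessary. Minimal tori with n planar ends exist exactly when n ≥ 4. An explicit five-ended torus answers a question of Bohle and Taimanov in the negative.

## 1. Introduction

A *planar-ended surface* is a complete conformal minimal immersion X: Σ∖P → ℝ³ of finite total curvature whose ends are all embedded and planar. Here Σ is a closed connected surface and P is a set of n points. Branch points are not allowed. Bryant [Br2] showed that the inversion of X extends to a conformal Willmore immersion of Σ with energy ∫H² dA = 4πn, and that all Willmore spheres arise in this way. Bohle and Taimanov [BT] showed that the Willmore tori arising in this way are exactly those with reducible spectral curve.

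The basic question is which Σ and n occur. The best previous results known to me are the following.

* **Spheres.** Non-flat examples exist exactly for n = 4, 6 and n ≥ 8 (Bryant [Br2, Br3], Peng–Xiao, Heller [H]).
* **Tori.** Four-ended examples exist on rectangular tori (Costa) and on all tori (Kusner–Schmitt), and there are no three-ended ones [KS]. Shamaev [Sh] constructed further tori with an even number of ends.
* **Non-orientable surfaces.** There are projective planes [Ku] and a Klein bottle [KS].
* **Higher genus.** Kusner and Schmitt left this case open because of the difficulty of removing periods and branch points.

I know of no earlier example of genus at least 2, and of no earlier torus with an odd number of ends.

Willmore surfaces of every genus exist, for instance Lawson's [L], but their conformal types are special. Minimizing the energy in a fixed conformal class [KSch] gives only *constrained* Willmore surfaces. Unconstrained Willmore immersions of every compact Riemann surface were known in codimension two [Br1]. We obtain them in codimension one.

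**Theorem 1.** *Let Σ be a closed connected surface, orientable or not, with any conformal structure. Every immersion Σ → ℝ³ is regularly homotopic to a conformal Willmore immersion which is the inversion of a planar-ended surface.*

**Theorem 2.** *If Σ is orientable of genus g ≥ 1, the number of ends in Theorem 1 can be any integer n ≥ 26g+6, and the minimal surface can be chosen with zero flux. Thus every conformal class and regular homotopy class contains Willmore immersions of all energies 4πn with n ≥ 26g+6.*

**Theorem 3.** *(a) A non-flat orientable planar-ended surface of any genus has at least four ends.*

*(b) For almost every Riemann surface of genus g ≥ 2, each planar-ended surface on it has at least (g−1)/2 ends.*

Part (a) was anticipated in [KS, §18]. Part (b) shows that the order of growth in Theorem 2 is optimal. I do not claim that the constant 26 is. In genus one we obtain the full analogue of the result for spheres.

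**Theorem 4.** *A planar-ended torus with n ends exists if and only if n ≥ 4. For each n ≥ 6, every conformal type occurs.*

By [BT], the spectral curve of a planar-ended torus is the double of an elliptic KP spectral curve. Bohle and Taimanov ask whether reducible spectral curves of tori in S³ are always of KdV type [BT, Appendix B].

**Theorem 5.** *There is a five-ended planar-ended square torus whose spectral curve is not of KdV type.*

The idea behind Theorems 1 and 2 is to postpone the planar ends. We first solve the period problem with a few poles of high order, where there is ample freedom. If the two Weierstrass spinors have their poles at different points, one complex inversion then replaces these poles by embedded planar ends without creating periods or branch points. For Theorem 4 we show that the period problem is a condition on the tangent cone of the spectral curve at one point, and that this cone can be prescribed generically.

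## 2. Spinors and complex inversion

Let M be a compact Riemann surface and S a spin bundle, so S² = K. For a pair s = (s₁,s₂) of sections of S put

$$\phi(s)=(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2).$$

We use the standard criterion [Br2], [BT, §2]: X = Re∫φ is planar-ended with ends P exactly when φ is null, holomorphic and nowhere zero on M∖P, has double poles without residues at P, and has imaginary periods. Every such φ equals φ(s) for some S and s.

Identify symmetric 2×2 matrices with ℂ³ by

$$\begin{pmatrix}u&w\\ w&v\end{pmatrix}\longmapsto (u-v,\ i(u+v),\ 2w).$$

Then ssᵀ corresponds to φ(s), and −4 det corresponds to the standard quadratic form.

Call a meromorphic pair s *admissible* if:

1. the forms s₁², s₁s₂, s₂² are exact;
2. s₁ and s₂ have no common zero;
3. wherever one of them has a pole of order at least 2, the other is finite and nonzero.

If s has poles of orders k₁,…,k_m, put n(s) = Σ(2kᵢ−1).

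**Lemma 6.** *Let s be admissible, and let F be a symmetric matrix with dF = ssᵀ. For every constant symmetric matrix A outside a proper algebraic subset, G = (F−A)⁻¹ has exactly n(s) poles, all simple, and dG has no zeros. Moreover dG = s̃s̃ᵀ with s̃ = iGs. Hence Re G, viewed as a map to ℝ³, is a planar-ended surface with n(s) ends and zero flux.*

The action of the complex conformal group on null curves is central in [Br3]. The point here is that condition 3 prevents branching.

*Proof.* The formula for dG is immediate. Put h = det(F−A).

Suppose h has a multiple zero at a point x where s is finite. Then F(x)−A and F′(x) ≠ 0 span a subspace on which det vanishes. Such a subspace has dimension one, so A ∈ F(x)+ℂF′(x). These lines fill a constructible set of dimension at most 2, and we choose A outside it. Then, away from the poles of s, the zeros of h are simple and are simple poles of G. At all other points where s is finite, G is finite and dG ≠ 0.

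At a simple pole of s we have F = B/z+C+O(z), with B ≠ 0 and det B = 0. For generic A, the function h has a simple pole. So G is holomorphic there. Since det G = 1/h has a simple zero, dG ≠ 0.

At a pole of order k ≥ 2, say of s₁, write s₁ = (az⁻ᵏ+…)√dz and s₂ = (b+…)√dz with ab ≠ 0. The entries of F−A are

$$u=\frac{a^2z^{1-2k}}{1-2k}(1+O(z)),\quad w=\frac{ab\,z^{1-k}}{1-k}(1+O(z)),\quad v=v_0+b^2z+O(z^2).$$

For generic A we have v₀ ≠ 0. Then h = uv−w² has a pole of order 2k−1, and G is holomorphic. Furthermore

$$\frac1{G_{22}}=v-\frac{w^2}{u}=v_0+\frac{k^2b^2}{(k-1)^2}\,z+O(z^2),$$

so dG ≠ 0.

Thus h has n(s) poles counted with multiplicity, and hence n(s) zeros. ∎

### Regular homotopy

Let f₀: Σ → ℝ³ be an immersion, and fix a conformal structure on Σ. If Σ is orientable, put M = Σ. Otherwise let M be the orientation cover, with antiholomorphic deck involution τ. For a function or form ω put $\omega^c=\overline{\tau^*\omega}$.

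Polar decomposition deforms df₀ to a conformal bundle monomorphism TΣ → ℝ³. On M this is Re φ₀ for a smooth, nowhere zero, null (1,0)-form φ₀. Pulling back the double cover of the punctured null cone gives a spin bundle S and a smooth pair s⁰ with φ₀ = φ(s⁰) [KS, Theorem 5].

In the non-orientable case $\phi_0^c=\phi_0$. We then obtain an antilinear operator j on sections of S, covering τ and preserving holomorphy, with

$$j(fs)=f^c\,js,\qquad (js)(jt)=-(st)^c,\qquad j^2=-1,\qquad s_2^0=js_1^0 .$$

Indeed, the first two identities determine j locally up to sign, and they give (js₁⁰, js₂⁰) = ±(s₂⁰, −s₁⁰). We take the plus sign. Call pairs of the form (s, js) *symmetric*.

**Lemma 7.** *Suppose S has an admissible pair s, symmetric if Σ is non-orientable. Then f₀ is regularly homotopic to the inversion of a conformal planar-ended surface, whose lift to M has n(s) ends and zero flux.*

*Proof.* Let X = Re G be given by Lemma 6. In the symmetric case, choose the primitive with $F^c=F$ as a map to ℂ³, and choose A in the Zariski dense set ℝ³. The entries of F−A then satisfy $u^c=-v$ and $w^c=w$. It follows that $G^c=G$ and that s̃ is symmetric, so X descends to Σ.

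Translate X so that it misses 0, and put f = −X/|X|². The differential of y ↦ −y/|y|² takes values in ℝ₊×SO(3). It lifts to ℝ₊×SU(2), because ℝ³∖0 is simply connected. Apply this lift to s̃. Since SU(2) preserves symmetric pairs, we obtain a pair s¹ of sections of S, symmetric when required, with df = Re φ(s¹). Since f is an immersion at the ends, s¹ extends continuously across them without zeros.

Now s⁰ and s¹ are nowhere zero sections of one real rank four bundle over the surface Σ. They are therefore homotopic through such sections. Hence df₀ and df are homotopic through monomorphisms, and the Smale–Hirsch theorem gives a regular homotopy. ∎

## 3. Systems of quadrics

Let 𝕂 be ℝ or ℂ, and let Q: V → 𝕂ʳ be a homogeneous quadratic map on a finite-dimensional space. For a linear functional λ on 𝕂ʳ, write λQ for the resulting quadratic form. Dimensions below are those of algebraic or semialgebraic sets over 𝕂.

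**Lemma 8.** *Let U ⊂ V be a subspace of codimension at most c. If rank λQ ≥ 2r+2c−1 for all λ ≠ 0, then dim(U∩Q⁻¹(0)) ≤ dim U − r.*

*Proof.* Each λQ has rank at least 2r−1 on U. The critical set of Q|U is the union of the kernels of these forms, over [λ] ∈ ℙʳ⁻¹. Its dimension is at most (r−1)+dim U−(2r−1). The regular zeros form a submanifold of codimension r. ∎

The next lemma is a weak form of a result of Agrachev (see [AS, Chapter 20]).

**Lemma 9.** *Let 𝕂 = ℝ. If λQ has positive index at least r²+2 for all λ ≠ 0, then Q has a zero at which dQ is surjective.*

*Proof.* We use induction on r, the case r = 0 being trivial. Write Q(·,·) for the associated bilinear map. After dividing by its kernel, we may assume that dQ is nonzero at every v ≠ 0.

Let v minimize |Q| on the unit sphere, and suppose Q(v) ≠ 0. The conditions w ⊥ v and Q(v,w) = 0 have codimension at most r+1. So some such w has ⟨Q(v),Q(w)⟩ < 0. For small t ≠ 0 we get |Q(v+tw)| < |Q(v)| and |v+tw| > 1, a contradiction. Thus Q(v) = 0.

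Write V = N⊕C with N = ker dQᵥ. The induced quadratic map N → coker dQᵥ has a target of smaller dimension, and its indices are at least r²+2−r. By induction it has a regular zero. Hence the map (w,c) ↦ Q(w)+2Q(v,c) on N⊕C has a regular zero. This map is the value at t = 0 of the polynomial family t⁻²Q(v+tw+t²c). The implicit function theorem finishes the proof. ∎

## 4. Proof of Theorem 2

Let M have genus g ≥ 1, and let S be any spin bundle.

**Lemma 10.** *Let q ∈ M, l ≥ g, and 0 ≠ γ ∈ H₁(M∖q,ℂ). The quadratic form $t\mapsto\int_\gamma t^2$ on H⁰(S(lq)) has rank at least l−3g+2.*

*Proof.* The space has dimension l, so we must bound the dimension of the kernel N by 3g−2. Let α be a closed 1-form, vanishing near q, which is Poincaré dual to γ. It is not exact.

For t ∈ N, the form α⁰˒¹t pairs to zero with H⁰(S(lq)). By Serre duality there is a smooth section β of S(−lq) with ∂̄β = α⁰˒¹t. This bundle has negative degree, so β is unique and linear in t. Put

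$$W(t)=t\,\partial\beta-\beta\,\partial t-t^2\alpha^{1,0}=t^2\big(d(\beta/t)-\alpha\big).$$

Locally α = da, and W(t) is the Wronskian of t and the holomorphic section β−at. At q, the orders of t and β are at least −l and l. Hence W(t) ∈ H⁰(K²(q)), a space of dimension 3g−2.

If t ≠ 0 and W(t) = 0, then α = d(β/t) off a finite set, which is impossible. So W is a homogeneous quadratic map N → ℂ³ᵍ⁻² without nontrivial zeros. Therefore dim N ≤ 3g−2. ∎

Fix n ≥ 26g+6, and let ε ∈ {0,1} be its parity. By Lemma 7 it suffices to find an admissible pair with n(s) = n.

**The first spinor.** Fix p ∈ M. Exactness of s₁² imposes 2g homogeneous equations on H⁰(S((2g+1)p)), which has dimension 2g+1. Choose a nonzero solution s₁. The primitive of s₁² has its only pole at p, and this pole is not simple because g ≥ 1. So s₁ has a pole of order k with 2 ≤ k ≤ 2g+1.

Its zero divisor Z = Σmₓx has degree g−1+k > 0. Choose x₀ ∈ Z and q ∉ Z∪{p}, and put

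$$l=\tfrac12(n-\varepsilon)+1-k\ \ge\ 11g+3 .$$

**The linear conditions.** Let V = H⁰(S(lq+εx₀)), and fix a coordinate z centred at x₀. Let U ⊂ V consist of those t such that s₁t is exact and, if ε = 1, the Laurent series of t/√dz at x₀ has no constant term. The form s₁t has poles only at p and q. Hence U has codimension at most 2g+2.

Consider the following linear functionals on U:

* the value at p;
* the coefficient of the pole of order l at q;
* the values at the points of Z, with the value at x₀ replaced by the residue if ε = 1.

None of them vanishes identically on U. To see this, we construct t = dw/s₁ with w ∈ H⁰(𝒪((k−1)p+(l−1)q)). The divisor E = p+q+Σ(mₓ+2)x has degree at most 2+3(g−1+k). Since l ≥ 5g+2k, we have k+l−2−deg E ≥ 2g−1. By Riemann–Roch, the jets of w along E can be prescribed arbitrarily.

Choose w with poles of full order at p and q, and with dw vanishing to order exactly mₓ at each x ∈ Z. If ε = 1, require at x₀ instead that dw/s₁ = (z⁻¹+O(z))√dz. Then t ∈ U, and all the functionals are nonzero at t.

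**The quadratic conditions.** Let Q: V → ℂ²ᵍ be given by the integrals of t² over loops in M∖{q,x₀} forming a basis of H₁(M). For t ∈ U, the form t² has no residue at x₀, and hence none at q. So it is exact if Q(t) = 0.

By Lemma 10, for λ ≠ 0,

$$\operatorname{rank}\lambda Q\ \ge\ l-3g+2\ \ge\ 8g+5=2(2g)+2(2g+3)-1 .$$

By Lemma 8, Q⁻¹(0) meets each hyperplane of U in dimension at most dim U−2g−1. But U∩Q⁻¹(0) has dimension at least dim U−2g. It therefore contains an s₂ at which none of our finitely many functionals vanishes.

The pair (s₁,s₂) is admissible, and n(s) = (2k−1)+(2l−1)+ε = n. ∎

This also proves Theorem 1 for orientable Σ of positive genus. In genus zero there is one regular homotopy class, and the round sphere suffices.

## 5. Proof of Theorem 1 for non-orientable surfaces

We need a symmetric admissible pair. Choose a piecewise smooth bouquet of circles in Σ whose complement is an open disc. Its preimage Γ ⊂ M is a τ-invariant graph, and M∖Γ consists of two discs D and τD. Choose distinct points p,q ∈ D.

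Let 𝒱 be the space of meromorphic sections of S with poles only at p and τq. For s ∈ 𝒱, the section js has poles only at τp and q, and $(s\,js)^c=s\,js$. Define a real quadratic map

$$Q(s)=\big([s^2],\ [s\,js],\ \operatorname{Res}_p(s\,js)\big)\in H^1(\Gamma,\mathbb C)\oplus H^1(\Gamma,\mathbb C)^c\oplus\mathbb C\cong\mathbb R^r .$$

The middle summand is the real subspace fixed by $\omega\mapsto\omega^c$.

Suppose Q(s) = 0. Then s² is exact, because M∖{p,τq} retracts onto Γ. Hence (js)² is exact. The two residues of s·js in D have sum zero, so both vanish. By symmetry so do those in τD. Thus s·js is exact too.

**Lemma 11.** *For every λ ≠ 0, the form λQ has infinite positive index on 𝒱.*

*Proof.* Write

$$\lambda Q(s)=B(s)+\operatorname{Re}\big(\kappa\operatorname{Res}_p(s\,js)\big),\qquad B(s)=\operatorname{Re}\Big(\int_a s^2+\int_b s\,js\Big).$$

Here κ ∈ ℂ, and a,b are complex cycles in Γ with $\overline{\tau_*b}=b$.

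We use the Runge and Mergelyan–Bishop theorems in their standard form. A section holomorphic near a compact set, or continuous on a graph, is a uniform limit there of meromorphic sections with poles in any given set meeting every complementary component.

*Case κ = 0.* Choose an edge e on which a or b has a nonzero coefficient, and an arc I in its interior. Consider continuous sections s on Γ supported in I∪τI. The restrictions x = s|I and y = (js)|I are independent, and

$$B(s)=\operatorname{Re}\int_I\big(a_ex^2-\overline{a_{\tau e}}\,y^2+2b_exy\big).$$

This is the real part of a nonzero complex quadratic form, so it takes positive values. Disjoint arcs give B-orthogonal sections. Since 𝒱 is dense in the continuous sections on Γ, the index is infinite.

*Case κ ≠ 0.* Let T be a complex m-dimensional space of sections whose nonzero elements have a pole at τq and no other pole. Choose an m-dimensional space J of sections holomorphic near q for which $(s,t)\mapsto\operatorname{Res}_q(s\,jt)$ is a perfect pairing of J and T.

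If s has a pole only at p and t ∈ T, the residue theorem on D gives

$$\lambda Q(s+t)=B(t)-\operatorname{Re}\big(\kappa\operatorname{Res}_q(s\,jt)\big)+O\big(\|s\|_\Gamma(\|s\|_\Gamma+\|t\|_\Gamma)\big).$$

By Runge's theorem, such sections s can approximate any element of J on a small disc around q while tending to zero on M∖D. Doing this for a basis of J, we find that pullbacks of λQ to J⊕T converge to

$$B(t)-\operatorname{Re}\big(\kappa\operatorname{Res}_q(s\,jt)\big).$$

This form is nondegenerate and vanishes on the half-dimensional subspace J. Its signature is therefore (2m,2m), and m is arbitrary. ∎

The positive index is lower semicontinuous in λ. By compactness of the unit sphere, for large k every λQ with λ ≠ 0 has positive index at least r²+8 on V = H⁰(S(kp+kτq)). By Lemma 9, the zero set of Q in V has real dimension at least dim V−r.

For large k, each of the conditions s(τp) = 0 and s(q) = 0 has real codimension 2 in V. For x ∉ {p,q,τp,τq}, the condition s(x) = s(τx) = 0 has real codimension 4. The latter conditions form a semialgebraic family with two real parameters. By Lemma 8, the zeros of Q satisfying any of these conditions form a set of dimension at most dim V−r−2.

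Choose a zero s outside this set. Then (s,js) is admissible, and Lemma 7 applies. ∎

## 6. Proof of Theorem 3

**(a)** We first show that the normals ν(pᵢ) at the ends of a non-flat planar-ended surface span ℝ³ (compare [HKM]). Near pᵢ write X = Re(aᵢ/z+bᵢ+cᵢz+O(z²)), with aᵢ null. Let M_ε be M with the discs |z| < ε removed. Green's formula gives

$$\int_{M_\varepsilon}|\nabla X_m|^2\,dA=\pi\varepsilon^{-2}\sum_i|a_{i,m}|^2+O(\varepsilon),$$

because the cross terms between aᵢ and cᵢ cancel. Now |∇Xₘ|² = 1−νₘ² and 2|aᵢ,ₘ|² = |aᵢ|²(1−νₘ(pᵢ)²). Add the identities for m = 1,2 and subtract the one for m = 3:

$$2\int_{M_\varepsilon}\nu_3^2\,dA=\pi\varepsilon^{-2}\sum_i|a_i|^2\nu_3(p_i)^2+O(\varepsilon).$$

If ν₃ vanishes at all the ends, it therefore vanishes identically. The Gauss map is then constant, by the open mapping theorem. This proves the claim, and shows that n ≥ 3.

For n = 3 we use the topological argument suggested in [KS, §18]. The inverted surface has a triple point at the centre of inversion, which is transverse by the claim. By the monotonicity formula, a non-flat X has no point of multiplicity 3 or more. A small generic perturbation of the inverted surface thus has exactly one triple point. By Banchoff's theorem [Ba], the number of triple points is congruent to the Euler characteristic modulo 2. So the surface is not orientable.

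**(b)** Let 𝒯 be the complex manifold of marked Riemann surfaces with n distinct points and a principal part d(aᵢ/z) at each, where aᵢ is nonzero and null. Its dimension is N = 3g−3+3n.

Each point of 𝒯 determines a unique ℂ³-valued meromorphic form φ with these principal parts and with imaginary periods Π. It depends real-analytically on the point. The locus where φ is null and nowhere zero is therefore a countable union of real submanifolds.

Suppose this locus projects onto a set of positive measure in Teichmüller space. A general curve has h⁰(S) ≤ 1 for all spin bundles, by the Gieseker–Petri theorem. So one of the submanifolds has dimension at least 6g−6 and contains a point over such a curve. Its tangent space T at that point satisfies

$$\dim_{\mathbb C}(T\cap iT)\ge 6g-6-N=3g-3-3n .$$

At this point write φ = φ(s), and let 𝒦 = {η ∈ H⁰(K)³ : φ·η = 0}. The sections s₁,s₂ of S(P) have no common zero. So every relation η₁s₁²+η₂s₁s₂+η₃s₂² = 0 with holomorphic forms ηᵢ has η₁ = s₂t₁ and η₃ = s₁t₂, where tᵢ ∈ H⁰(S(−P)). Hence dim 𝒦 ≤ 2.

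Regard φ as a section of the holomorphic bundle over 𝒯 with fibre H⁰(K(2P))³. Let v ∈ T∩iT. The derivative ∂̄ᵥφ has no poles, since the principal parts vary holomorphically. Differentiating φ·φ = 0 along v and iv shows that ∂̄ᵥφ ∈ 𝒦. Thus

$$T_0=\{v\in T\cap iT:\bar\partial_v\phi=0\}$$

has complex dimension at least 3g−5−3n. On T₀ we have ∂̄Π = 0. Since Π is imaginary, dΠ = 0 on T₀.

For η ∈ H⁰(K)³, let L_η(v) be the intersection pairing of dΠ(v) ∈ H¹(M,ℂ³) with [η]. Represent a tangent vector v to 𝒯 by variations ȧᵢ and a Beltrami differential μ vanishing near P. The variation of φ is closed, with (0,1)-part μφ. Stokes' theorem gives

$$L_\eta(v)=\int_M\mu\phi\wedge\eta\ \pm\ 2\pi i\sum_i\operatorname{Res}_{p_i}\big(z^{-1}\dot a_i\cdot\eta\big).$$

So L_η is complex linear, and it is nonzero unless η ∈ 𝒦. These functionals span a space of dimension at least 3g−2 and vanish on T₀. Therefore

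$$3g-5-3n\le N-(3g-2)=3n-1 .$$

Since n is an integer, 2n ≥ g−1. ∎

## 7. Tori

Let M = ℂ/Λ, with Weierstrass functions ℘, ζ, σ and quasi-periods η(ω) = ζ(z+ω)−ζ(z). For (k,α) ∈ ℂ² with α ∉ Λ, the function

$$\Phi(z)=e^{kz}\frac{\sigma(z+\alpha)}{\sigma(z)\sigma(\alpha)}=\frac1z+k+\zeta(\alpha)+O(z)$$

has multiplier ω ↦ exp(kω+αη(ω)).

We fix a base point according to the parity of n.

* For odd n, put (k₀,α₀) = (0,0) and ξ = ζ.
* For even n, let α₀ ∉ Λ be a half-period, put k₀ = −ζ(α₀), and let ξ be Φ at (k₀,α₀).

In both cases ξ is odd, and the multiplier χ at (k₀,α₀) takes values in {±1}. Functions with multiplier χ, multiplied by √dz, are sections of a spin bundle.

For distinct points P = (p₁,…,pₙ), let E(P) be the space of meromorphic functions with multiplier χ whose poles are simple and lie in P, and whose constant Laurent term vanishes at each pᵢ.

As in [KS], E(P) is the kernel of a skew matrix Ω(P) of even size. For even n, write the functions as Σaᵢξ(z−pᵢ), so that Ωᵢⱼ = ξ(pᵢ−pⱼ) for i ≠ j. For odd n, write them as a₀+Σaᵢξ(z−pᵢ) with a₁+…+aₙ = 0, and add the border Ωᵢ₀ = 1 = −Ω₀ᵢ.

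Call P *good* if E(P) has a basis s = (s₁,s₂) that has a pole at each pᵢ and no zero off P. The good configurations form a constructible subset of Mⁿ. For good P, the form φ(s)dz satisfies the criterion of §2, except possibly for its periods.

### 7.1 The spectral determinant

Let ℋ(k,α) be the n-dimensional space of functions with multiplier exp(kω+αη(ω)) and at most simple poles, all in P. Let C: ℋ → ℂⁿ take the constant terms at P. In the basis Φ(z−pⱼ), the map C has a matrix ℒ with diagonal entries k+ζ(α) and other entries Φ(pᵢ−pⱼ). This is Krichever's matrix [Kr]. Put

$$F_P(k,\alpha)=\sigma(\alpha)\det\mathcal L .$$

The following form of the spectral equation goes back to D'Hoker and Phong [DP].

**Lemma 12.** *We have $F_P=H_P(k+\partial_\alpha)\,\sigma(\alpha)$, where*

$$H_P(k)=\sum_{\mathfrak m}k^{\,n-2|\mathfrak m|}\prod_{\{i,j\}\in\mathfrak m}\wp(p_i-p_j)$$

*and 𝔪 runs over all sets of disjoint pairs in {1,…,n}.*

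*Proof.* Write pᵢⱼ = pᵢ−pⱼ. Frobenius' elliptic determinant formula reads

$$\sigma(\alpha)\det\big(\Phi(p_{ij}+\epsilon_i)\big)=\frac{e^{k\sum\epsilon_i}\,\sigma(\alpha+\sum\epsilon_i)}{\prod\sigma(\epsilon_i)}\prod_{i<j}\frac{\sigma(p_{ij}+\epsilon_i-\epsilon_j)\,\sigma(p_{ij})}{\sigma(p_{ij}+\epsilon_i)\,\sigma(p_{ij}-\epsilon_j)} .$$

Take the constant term in every εᵢ. The left side gives F_P. On the right, σ(ε) = ε+O(ε⁵), and the factor indexed by i<j equals 1+℘(pᵢⱼ)εᵢεⱼ modulo εᵢ² and εⱼ². Expanding gives the formula. ∎

Choose an oriented basis ω₁,ω₂ of Λ. By Legendre's relation,

$$x_m=(k-k_0)\omega_m+(\alpha-\alpha_0)\eta(\omega_m),\qquad m=1,2,$$

are linear coordinates centred at the base point.

**Lemma 13.** *If P is good, F_P vanishes to order at least two at the base point. If its quadratic part is a nonzero complex multiple of a real definite form in x₁,x₂, then P is the set of ends of a planar-ended torus.*

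*Proof.* Near the base point, ℋ is a holomorphic vector bundle and det C is F_P times a unit. For even n this is clear. For odd n use the frame

$$\sigma(\alpha)\Phi(z-p_1),\qquad e^{kp_j}\Phi(z-p_j)-e^{kp_1}\Phi(z-p_1)\quad(j\ge2),$$

which extends as a frame across α = 0.

At the base point, ker C = E(P). For f in that fibre of ℋ, the residue theorem gives

$$\sum_i\operatorname{Res}_{p_i}(s_a)\,C_i(f)=\sum_i\operatorname{Res}_{p_i}(s_af)=0 .$$

The residue vectors of s₁ and s₂ are independent, so they form a basis of the dual of coker C. Hence det C vanishes to order at least two. Its quadratic part is a nonzero multiple of the determinant of the derivative ker C → coker C.

To compute this derivative, extend s_b to a local section f of ℋ and differentiate in the direction (x₁,x₂). Then ḟ(z+ωₘ) = χ(ωₘ)(ḟ(z)+xₘs_b(z)). Integrating around a period parallelogram gives

$$2\pi i\sum_i\operatorname{Res}_{p_i}(s_a)\,C_i(\dot f)=x_1\int_{\omega_2}s_as_b\,dz-x_2\int_{\omega_1}s_as_b\,dz .$$

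Let A₁,A₂ ∈ ℂ³ be the periods of φ(s)dz. The quadratic part of F_P is thus a nonzero multiple of (x₁A₂−x₂A₁)·(x₁A₂−x₂A₁).

Under the hypothesis, we can scale s so that the Gram matrix of A₁,A₂ is real and negative definite. By Witt's theorem, an element of SO(3,ℂ) carries A₁,A₂ into iℝ³. It is induced by a change of the basis s in SL(2,ℂ). ∎

### 7.2 Prescribing the tangent cone

Let Lₙ be the space of polynomials H of degree at most n, with the parity of n, such that H(k+∂_α)σ(α) vanishes at the base point. Its dimension is ⌊n/2⌋. For H ∈ Lₙ, let q_H be the quadratic part of this function at the base point.

**Lemma 14.** *For every lattice and every n ≥ 6, the map H ↦ q_H from Lₙ to binary quadratic forms is onto.*

*Proof.* Let θ have the parity of m, and write θᵢ = θ⁽ⁱ⁾(0). The function (k+∂_α)ᵐθ is even in (k,α). Its coefficients of 1, k², kα, α² are

$$\Big(\theta_m,\ \tbinom m2\theta_{m-2},\ m\theta_m,\ \tfrac12\theta_{m+2}\Big).$$

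It suffices to show that four such rows are independent.

For odd n take θ = σ. Then θ₁,θ₃,…,θ₉ are 1, 0, −g₂/2, −6g₃, −9g₂²/4. The rows for m = 1,3,5,7 have determinant

$$\begin{vmatrix}1&0&1&0\\0&3&0&-g_2/4\\-g_2/2&0&-5g_2/2&-3g_3\\-6g_3&-21g_2/2&-42g_3&-9g_2^2/8\end{vmatrix}=12(g_2^3-27g_3^2)\ne0 .$$

For even n let e = ℘(α₀), let e′,e″ be the other two half-period values, and put δ = (e−e′)(e−e″). Define θ by

$$\sigma(\alpha_0+\alpha)=\sigma(\alpha_0)\exp(-k_0\alpha-e\alpha^2/2)\,\theta(\alpha).$$

Up to a unit, H(k₀+k+∂_α)σ(α₀+α) equals H̃(κ+∂_α)θ evaluated at κ = k−eα. Here H̃ = exp(−e∂ₖ²/2)H, and H ↦ H̃ is an automorphism of the even polynomials of degree at most n. So we may work with θ.

This function is even, with (log θ)″ = e−℘(α₀+α). At α₀ we have ℘″ = 2δ, ℘⁽⁴⁾ = 24eδ and ℘⁽⁶⁾ = 288e²δ+144δ². Therefore θ₀,θ₂,…,θ₈ are 1, 0, −2δ, −24eδ, −288e²δ−4δ². The rows for m = 0,2,4,6 have determinant

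$$\begin{vmatrix}1&0&0&0\\0&1&0&-\delta\\-2\delta&0&-8\delta&-12e\delta\\-24e\delta&-30\delta&-144e\delta&-144e^2\delta-2\delta^2\end{vmatrix}=-64\,\delta^2(e'-e'')^2\ne0 .\qquad∎$$

**Lemma 15.** *For n ≥ 2, the constructible set 𝒞ₙ = {cH_P : c ≠ 0, P good} is dense in Lₙ.*

*Proof.* Lemma 13 gives 𝒞ₙ ⊂ Lₙ. For n = 2,3 the space Lₙ is a line, so we need only one good configuration.

For n = 2 take P = (0,α₀) and s = (ξ(z), ξ(z−α₀)). This is good because ξ vanishes exactly at α₀.

For n = 3 put fᵢⱼ = ζ(z−pᵢ)−ζ(z−pⱼ)+ζ(pᵢ−pⱼ). Choose p₁,p₂ with 2p₁ ≠ 2p₂ in M, and let p₃ be a zero of f₁₂. Then f₂₃ and f₃₁ form a basis of E(P). Their only possible zeros off P are p₂+p₃−p₁ and p₃+p₁−p₂ respectively, and these differ.

We now pass from n to n+2 by inserting a close pair of points. Let P be good. Translate so that 0 ∉ P and the Wronskian of s is nonzero at 0. Normalize the basis so that s = (1,z)+O(z²).

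For P′ near P, eliminate the two new indices from Ω(P′∪{ε,−ε}) by a Schur complement. Since ξ(2ε) ∼ 1/(2ε), the result Ω_ε(P′) is a skew matrix, holomorphic in (ε,P′), with Ω₀ = Ω. Also

$$\operatorname{Pf}\Omega(P'\cup\{\varepsilon,-\varepsilon\})=\pm\xi(2\varepsilon)\operatorname{Pf}\Omega_\varepsilon(P').$$

By induction from n = 1,2, this identity shows that Pf Ω never vanishes identically. Hurwitz's theorem then gives configurations P_ε → P with Pf Ω_ε(P_ε) = 0. The kernels are two-dimensional and converge to ker Ω(P).

Hence E(P_ε∪{ε,−ε}) has a basis

$$s^\varepsilon(z)=r^\varepsilon(z)+\frac{r^\varepsilon(-\varepsilon)\,\xi(z-\varepsilon)-r^\varepsilon(\varepsilon)\,\xi(z+\varepsilon)}{\xi(2\varepsilon)} .$$

Here $r^\varepsilon$ is the sum of the terms with the old indices, and $r^\varepsilon\to s$. We may normalize it so that $r^\varepsilon=(1,z)+O(z^2)$, uniformly in ε. Putting z = εy, we find

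$$\big(s_1^\varepsilon,\ \varepsilon^{-1}s_2^\varepsilon\big)\longrightarrow\Big(\frac{y^2+3}{y^2-1},\ \frac{y(y^2-5)}{y^2-1}\Big).$$

The limit has poles at ±1 and no common zero. So for fixed R and small ε there is no common zero in |z| ≤ R|ε|. On the rest of a fixed small disc, $s^\varepsilon-r^\varepsilon=O(1/R)$, so $s_1^\varepsilon\ne0$ if R is large. Outside that disc, the poles and the absence of common zeros persist from s. Thus the new configuration is good.

By the formula in Lemma 12,

$$H_{P_\varepsilon\cup\{\varepsilon,-\varepsilon\}}\big/\wp(2\varepsilon)\longrightarrow H_P .$$

By induction, the closure of 𝒞ₙ₊₂ contains Lₙ. This is a hyperplane of Lₙ₊₂, and it is disjoint from 𝒞ₙ₊₂ by degree. The complement of a nonempty constructible set in its closure has smaller dimension than the set. So dim 𝒞ₙ₊₂ > dim Lₙ, as required. ∎

**Proof of Theorem 4.** Let n ≥ 6. By Lemmas 14 and 15, the forms q_H with H ∈ 𝒞ₙ contain a nonempty Zariski open set of binary quadratic forms. The real definite forms in x₁,x₂ are Zariski dense, so one of them occurs. Lemma 13 gives a planar-ended surface with n ends on ℂ/Λ.

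The case n = 4 is [KS, Theorem 27], and n ≤ 3 is excluded by Theorem 3(a). The case n = 5 is constructed next. ∎

## 8. A torus with five ends: proof of Theorem 5

Take the square lattice with ℘′² = 4℘³−4℘, and let a be the area of a fundamental domain. Then η(ω) = πω̄/a. Put

$$R=\wp^2-\tfrac35,\qquad s_1=\frac{R'}{2R},\qquad s_2=\frac{\rho}{R},\qquad \rho^2=-\frac{24\pi}{5a}.$$

Let P consist of 0 and the four simple zeros of R.

**The ends.** Direct differentiation gives R″ = 20℘R. So at the zeros of R, both s₁ and s₂ have simple poles without constant terms. At 0, the odd function s₁ has a simple pole and s₂ vanishes. Since s₂ has no other zero, the pair has no common zero.

**The periods.** The form s₁s₂dz is exact, and

$$s_1^2=5\wp-\tfrac14(R'/R)',\qquad \frac1{R^2}=\frac{25}{24}-\frac{25}{96}\sum_{R(p)=0}\frac{\wp(z-p)}{\wp(p)} .$$

The second identity follows from R′(p)² = −96℘(p)/25 and evaluation at z = 0. Since Σ1/℘(p) = 0, we obtain

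$$\int_\omega s_1^2\,dz=-\frac{5\pi}{a}\,\bar\omega,\qquad \int_\omega s_2^2\,dz=-\frac{5\pi}{a}\,\omega .$$

These are complex conjugates, so φ(s)dz has imaginary periods. We have constructed a planar-ended torus with five ends.

**The spectral curve.** The symmetry z ↦ iz shows that H_P has no k³ term. Since E(P) ≠ 0, we have F_P(0,0) = 0. With σ⁽⁵⁾(0) = −2 this gives H_P = k⁵+2k. Put λ = k+ζ(α) and ℘ = ℘(α). By Lemma 12, the equation F_P = 0 becomes

$$\lambda^5-10\wp\lambda^3-10\wp'\lambda^2+(12-15\wp^2)\lambda-2\wp\wp'=0 .$$

By [BT, Corollary 2.5], the compact normalization 𝒮 of this curve, with one puncture, is a component of the spectral curve. It covers M, so it has positive genus. The involution ι(λ,α) = (−λ,−α) inverts the multipliers, and therefore fixes the puncture.

Suppose 𝒮 were a KdV spectral curve. It would then be a double cover of ℙ¹ branched at the puncture. In positive genus the stabilizer of a point in the automorphism group is finite cyclic. So the covering involution would be ι, and 𝒮/ι would be rational.

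To exclude this, use the ι-invariant functions u = λ²/℘ and y = ℘′/(λ℘). They satisfy uy² = 4−4/℘², and the equation of the curve becomes

$$3uy^2+2(5u+1)y=u^2-10u-3 .$$

In particular u is nonconstant, since otherwise y and ℘ would be constant. Completing the square gives

$$(3uy+5u+1)^2=(u-1)^2(3u+1).$$

So t = (3uy+5u+1)/(u−1) satisfies t² = 3u+1, and y = (t²−6t+2)/(3(t−1)). Hence

$$\frac4{\wp^2}=4-uy^2=-\frac{(t-2)^3(t+2)(t-7)}{27(t-1)} .$$

Both t and ℘ are ι-invariant. Thus 𝒮/ι maps nonconstantly to the genus one curve

$$Y^2=(t-1)(t-2)(t+2)(t-7),$$

and is not rational. ∎
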